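\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MMgrad}{\mathcal{M}_{\mathrm{grad}}}
\newcommand{\CONE}{\mathsf{Cone}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\idx}{index}
\DeclareMathOperator{\Cut}{Cut}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Question}[equation]{Question}
\numberwithin{equation}{section}

\title[Expanding solitons over links of positive scalar curvature]{Gradient expanding solitons asymptotic to 4-dimensional cones over links of positive scalar curvature}
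\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cone over a closed, orientable 3-manifold of positive scalar curvature is the asymptotic cone of a gradient expanding Ricci soliton with at most isolated orbifold singularities. For cones of non-negative scalar curvature this proves a conjecture of Bamler and Chen, who treated the links $S^3/\Gamma$.

We first extend their degree theory to all links of positive scalar curvature. We then evaluate the expander degree over very wide cones, where the solitons resemble hyperbolic orbifolds, and find that it is positive for every boundary connected sum of copies of $D^4/\Gamma$ and $S^1\times D^3$. We also show, in all dimensions, that an expanding soliton asymptotic to a cone is gradient.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and brief summary of the main results}
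Singularities of 4-dimensional Ricci flows can be modeled on cones of non-negative scalar curvature. One hopes to restart the flow at such a singularity by inserting an expanding soliton. This led Bamler and Chen \cite{BC} to the following problem, in which isolated orbifold points are allowed.

\begin{Question}\label{Q}
Is every 4-dimensional cone with $R\geq 0$ the asymptotic cone of a gradient expanding soliton with $R\geq0$?
\end{Question}

They gave a positive answer for links diffeomorphic to $S^3/\Gamma$. They conjectured \cite[\S1.4]{BC} that the answer is positive for every orientable link, and that the soliton can be found on the interior of a boundary connected sum
\begin{equation}\label{eq_X}
X=(D^4/\Gamma_1)\,\#_\partial\cdots\#_\partial\,(D^4/\Gamma_i)\,\#_\partial\,(S^1\times D^3)\,\#_\partial\cdots\#_\partial\,(S^1\times D^3).
\end{equation}
Here the finite groups $\Gamma_j\subset SO(4)$ act freely on $S^3$.

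We prove this conjecture, under a weaker hypothesis. The cone $dr^2+r^2h$ has $R\geq0$ exactly if $R_h\geq6$, and we only need $R_h>0$. The weaker hypothesis is essential to the proof, which passes through cones of negative scalar curvature even if the given cone has $R\geq0$.

\subsection{Historical context}
Expanding solitons coming out of cones were constructed under positivity assumptions on the curvature operator by Schulze and Simon \cite{SS} and Deruelle \cite{De}, under the weak PIC1 condition by Chan, Lee and Peachey \cite{CLP}, and in the K\"ahler case by Conlon and Deruelle \cite{CD}. The degree theory of \cite{BC}, which is related to Anderson's theory for Poincar\'e--Einstein metrics \cite{An08}, needs only $R\geq0$. It was used in \cite{BCC} to find a non-K\"ahler expander with a K\"ahler asymptotic cone.

The closest work on other topologies is due to Rajan \cite{Ra}. He defined a degree that counts only $SO(2)\times SO(3)$-invariant solitons, with no sign condition on the scalar curvature, and showed that it equals $1$ for $S^1\times D^3$. His result does not cover links without symmetry. See \cite{DOS} for recent work on the role of unstable expanders.

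\subsection{Statement of the results}
Fix $30\leq k^*<\infty$. Links have regularity $C^{k^*}$, and $X$ denotes a compact, connected 4-orbifold with isolated singularities. Following \cite{BC}, we call $X$ \emph{admissible} if $\partial X$ is non-empty, regular and carries a metric of positive scalar curvature, and if $X$ is covered by a manifold with $H_2=0$ and torsion-free $H_1$.

Let $\MMgrad(X)$ be the space, defined in \cite[\S3]{BC}, of gradient expanding solitons on $\Int X$ that are asymptotic to a cone over $\partial X$, modulo compactly supported diffeomorphisms. The map $\Pi$ sends a soliton to its cone. Let $\CONE_+(\partial X)$ be the set of cones $dr^2+r^2h$ with $R_h>0$. Our main result is the following.

\begin{Theorem}\label{Thm_main}
Let $(N,h)$ be a closed, connected, orientable Riemannian 3-manifold with $R_h>0$. Then there are an orbifold $X$ of the form \eqref{eq_X} with $\partial X\approx N$ and a complete gradient expanding soliton on $\Int X$ that is asymptotic to $dr^2+r^2h$. If the cone has non-negative scalar curvature, then so does the soliton.
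\end{Theorem}

It follows from two statements about the expander degree $\deg_{\exp}$ of \cite{BC}.

\begin{Theorem}\label{Thm_proper}
If $X$ is admissible, then $\Pi:\MMgrad(X)\to\Pi(\MMgrad(X))\cup\CONE_+(\partial X)$ is proper over $\CONE_+(\partial X)$, and its degree over any cone in $\CONE_+(\partial X)$ equals $\deg_{\exp}(X)$. In particular, if $\deg_{\exp}(X)\neq0$, then every such cone is attained.
\end{Theorem}

\begin{Theorem}\label{Thm_degree}
If $X$ is of the form \eqref{eq_X}, then $\deg_{\exp}(X)\geq1$.
\end{Theorem}

The proof of Theorem~\ref{Thm_degree} uses the next result, which answers another question from \cite[\S1.3]{BC}. It was known for positive curvature operator \cite{De}, and along $C^1$-deformations of a gradient soliton \cite{BC}.

\begin{Theorem}\label{Thm_gradient}
Let $(M^n,g,V)$ be an expanding soliton on a connected orbifold with isolated singularities. Suppose that outside a compact set $V=-\frac12r\partial_r$ and $|\nabla^m(g-\gamma)|=O(r^{-2-m})$ for $m\leq6$, where $\gamma=dr^2+r^2h$ is a cone over a closed manifold. Then $V$ is a gradient vector field.
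\end{Theorem}

\subsection{Open questions}
We do not prove that $\deg_{\exp}(X)=1$ in Theorem~\ref{Thm_degree}, although we expect it. We also do not treat non-orientable links, or links whose scalar curvature is somewhere non-positive.

\subsection{Overview of the proof}
Theorem~\ref{Thm_gradient} is proved in Section~\ref{sec_gradient}. The vector field is gradient up to an error of Gaussian decay, which allows us to use the potential equation of Feldman, Ilmanen and Ni \cite{FIN} as one would on a closed manifold.

In Section~\ref{sec_proper} we replace the entropy argument of \cite{BC} by a sharp comparison with Bryant's negatively curved expanders. It is an analog of Lee's gradient estimate for Poincar\'e--Einstein metrics \cite{Lee}. Chan and Lai \cite{CL} recently proved a similar comparison for steady solitons.

Theorem~\ref{Thm_proper} allows us to compute the degree over the cone with link $\approx\Lambda^2h$, where $h$ is conformally flat and $\Lambda\gg1$. In Section~\ref{sec_stable} we show that \emph{every} soliton on $\Int X$ over this cone is strictly stable, so it counts with sign $+1$. In Section~\ref{sec_existence} we construct one such soliton.

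Section~\ref{sec_stable} is the main part of the paper. Its starting point is the idea of Dutta and Javaheri \cite{DJ} and Li, Qing and Shi \cite{LQS} that Busemann functions of a Poincar\'e--Einstein metric are subsolutions of the Yamabe equation at infinity. The new difficulty is a layer between the almost Einstein core and the conical end, in which the geometry is unknown. A single defect in this layer changes the Yamabe quotient only by about $\Lambda^{-1}$. We detect it by proving the subsolution inequality with relative error $\Lambda^{-6/5}$.

\section{Preliminaries}
\subsection{Conventions and basic identities}
An expanding soliton satisfies $\Ric+\frac12\LL_Vg+\frac12g=0$. On a 4-dimensional, asymptotically conical gradient soliton we write $V=\nabla f=-\nabla F$ and $\triangle_f=\triangle+\nabla_{\nabla F}$. We normalize $F$ so that
\begin{equation}\label{eq_id}
\nabla^2F=\Ric+\tfrac12g,\qquad F=|\nabla F|^2+R+2,\qquad \triangle_fF=F.
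\end{equation}
By \cite[\S2.3]{BC} we have $\triangle F=R+2>0$, so $|\nabla F|^2<F$. The Einstein operator is $L_g=\triangle_f+2\Rm$. We fix the constants
\[ \mu=\tfrac1{\sqrt6},\qquad \beta=\tfrac{\sqrt{33}-3}{2}=1.372\ldots,\qquad \sigma=\beta\mu. \]
They satisfy
\begin{equation}\label{eq_const}
\sigma^2+3\mu\sigma=1,\qquad 1-2\sigma^2=0.372\ldots>\tfrac13.
\end{equation}
Hyperbolic space $\IH^4$ is scaled to have curvature $-\mu^2$. The radial solution of $\triangle\varphi=\varphi$ on $\IH^4$ with $\varphi(0)=1$ grows like $e^{\sigma d}$. We write $u\asymp v$ if $u/v$ lies between two positive constants.

\subsection{Results of Bamler and Chen}
We use the following facts from \cite{BC}.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B_gauge} (\S2.4) Suppose that an expanding soliton satisfies $g=\gamma+O(r^{-2})$, with two derivatives, and $V=-\frac12r\partial_r+O(1)$. Then there are coordinates at infinity in which $V=-\frac12r\partial_r$ and $|\nabla^m(g-\gamma)|\leq C_mr^{-2-m}$ for $r\geq R_0$ and $m\leq k^*-4$. On $\{r\geq R_0\}$, $g$ is the time-$1$ slice of a Ricci flow that starts at $\gamma$ and satisfies $|\nabla^m\Rm|\leq C_mr^{-2-m}$. The constants depend only on scale-invariant curvature and injectivity radius bounds for $\gamma$.
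\item\label{B_scal} (\S3.3) A gradient soliton asymptotic to a cone with $R\geq0$ has $R\geq0$.
\item\label{B_ALE} (\S4.3) In a 4-manifold with $H_2=0$ and torsion-free $H_1$, no compact domain has interior diffeomorphic to a non-flat Ricci-flat ALE space.
\item\label{B_compact} (\S\S3.6, 4.4) A sequence in $\MMgrad(X)$ with convergent cones subconverges if the curvature is uniformly bounded, unit balls have uniformly positive volume, and $|\nabla F|$ and the diameter are uniformly bounded on the complement of each set $\{r>R\}$, $R\geq R_0$.
\item\label{B_Schauder} (\S5.2) On a complete manifold of bounded geometry, consider the operator $\triangle+\nabla_W+b$ on tensors, where $\nabla W$ and $b$ are bounded with their derivatives and $b\leq-c<0$. It has a bounded inverse $C^{j,\alpha}\to C^{j+2,\alpha}$, whose norm depends only on these bounds and not on $\sup|W|$.
\item\label{B_degree} (\S10) Let $\mathcal C$ be an open set of cones over which $\Pi|_{\MMgrad(X)}$ is proper. Then each $\gamma\in\mathcal C$ has an integer degree, which is determined near the fiber over $\gamma$ and is constant along line segments in $\mathcal C$. If $\ker L_g=0$ for all solitons in the fiber, then the degree is $\sum(-1)^{\idx(-L_g)}$. For cones with $R\geq0$ it equals $\deg_{\exp}(X)$.
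\end{enumerate}
In \cite[\S10]{BC} the construction in \ref{B_degree} is written for cones with $R\geq0$. The sign is used there only to obtain properness. The Banach manifold structure, the preservation of the gradient condition and the orientation are established along all of $\MMgrad(X)$.

\subsection{Two estimates in terms of the potential}
By \eqref{eq_id}, the conformal metric $\hat g=e^Fg$ satisfies
\begin{equation}\label{eq_hat}
\Ric_{\hat g}=\tfrac12dF^2-\tfrac12(1+F)e^{-F}\hat g\geq-\tfrac12\hat g,\qquad \triangle_{\hat g}F=Fe^{-F}.
\end{equation}

\begin{Lemma}\label{Lem_basic}
Consider a soliton in $\MMgrad(X)$, lifted to a manifold cover as in the definition of admissibility. Let $A\geq1$.
\begin{enumerate}[label=(\alph*)]
\item If $F(x)\leq A$ and $|B(x,1)|\geq v>0$, then the injectivity radius and all curvature derivatives on $B(x,1)$ are controlled in terms of $A$ and $v$.
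\item We have $d(x,\{F\geq A\})\leq\sigma^{-1}\log_+(1/F(x))+C(A)$ for all $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Since $|\nabla\sqrt F|\leq\frac12$, the function $F$ is bounded on $B(x,2)$. There $\hat g$ is bilipschitz to $g$ and has bounded Ricci curvature. If its harmonic radius were not bounded below, then Anderson's blow-up argument \cite{An90} would produce a complete, non-flat, Ricci-flat limit with Euclidean volume growth. By \cite{CN} this limit is ALE, contradicting \ref{B_ALE}. Elliptic regularity for \eqref{eq_hat} gives the higher derivative bounds.

(b) Suppose that $F\leq\frac18$ on the $\hat g$-ball of radius $D$ about $x$. Put $u=\varphi(d_{\hat g}(x,\cdot))/4\varphi(D)$ and $\Psi=u-2u^2$. Laplace comparison gives
\[ \triangle_{\hat g}\Psi\leq\Psi-2u^2\leq\Psi e^{-\Psi}, \]
and $\Psi=\frac18$ on the boundary. As $ze^{-z}$ increases on $[0,1]$, we get $F(x)\leq\Psi(x)\leq Ce^{-\sigma D}$. Where $F\leq A$ we have $\triangle_{\hat g}F\geq e^{-A}F$, and the corresponding linear comparison bounds the distance from any point of $\{F\geq\frac18\}$ to $\{F\geq A\}$. Finally, $d_g\leq d_{\hat g}$.
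\end{proof}

\section{The gradient condition}\label{sec_gradient}
\begin{proof}[Proof of Theorem~\ref{Thm_gradient}]
Call a tensor \emph{rapid} if it and its derivatives are $O(e^{-cr^2})$ for all $c<\frac14$. For such $c>0$ and large $r$, the functions $e^{-cr^2}$ and $r^{-1}$ are supersolutions of $\triangle-\nabla_V+Cr^{-2}$.

The Bianchi identity gives $\triangle V+\Ric(V)=0$. So the Hodge Laplacian satisfies
\begin{equation}\label{eq_Hodge}
-(dd^*+d^*d)V^\flat=-2\Ric(V)=\LL_VV^\flat+V^\flat.
\end{equation}
The same equation holds for $\omega=dV^\flat$. Because $\gamma$ is a cone, $\nabla V=-\frac12\mathrm{id}+O(r^{-2})$. Hence $\omega=O(r^{-2})$ and
\[ (\triangle-\nabla_V)|\omega|\geq-Cr^{-2}|\omega|. \]
Comparing with $Ce^{-cr^2}+\eps r^{-1}$, letting $\eps\to0$ and using local elliptic estimates, we find that $\omega$ is rapid. By Cartan's formula, \eqref{eq_Hodge} reads
\[ V^\flat=df_0-d^*\omega-\iota_V\omega,\qquad f_0:=\DIV V-|V|^2. \]
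So $V-\nabla f_0$ is rapid.

Put $\mathcal P(f)=2\triangle f-|\nabla f|^2+R-f+\frac n2$. Since $\DIV V+R+\frac n2=0$, the function $\mathcal P(f_0)$ is rapid. For $f=f_0-2\log w$ the equation $\mathcal P(f)=0$ becomes
\[ -4\triangle_{f_0}w+2w\log w+\mathcal P(f_0)w=0. \]
The constants $e^{\pm K}$ are super- and subsolutions for large $K$. So on each domain of an exhaustion there is a solution between them with boundary value $1$. As $w\log w$ has the sign of $w-1$, the barriers $Ce^{-cr^2}$ bound $|w-1|$ uniformly. In the limit we obtain $f$ with $\mathcal P(f)=0$ such that $W=\nabla f-V$ is rapid.

The tensor $S=\Ric+\nabla^2f+\frac12g=\frac12\LL_Wg$ satisfies $\DIV S-S(\nabla f)=\frac12d\mathcal P(f)=0$. Since $-f=\frac14r^2+O(1)$, we may integrate by parts:
\[ \int|S|^2e^{-f}=\int\langle S,\nabla W\rangle e^{-f}=0. \]
So $W$ is a Killing field. A non-zero Jacobi field along a ray on which $|{\Rm}|=O(r^{-2})$ decays at most polynomially. Hence $W=0$.
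\end{proof}

\section{Properness over links of positive scalar curvature}\label{sec_proper}
\subsection{The Bryant solitons}\label{subsec_model}
For small $F_*>0$ consider the rotationally symmetric soliton $dt^2+a(t)^2g_{S^3}$ with potential $F_B(t)$ and $F_B(0)=F_*$; see \cite{Br}. We call it the \emph{model}. Put
\[ P=F_B',\qquad\phi=a'/a,\qquad k=a''/a,\qquad\Theta=\phi^2-a^{-2},\qquad G=2(\Theta-k). \]
Its sectional curvatures are $-k$ and $-\Theta$. The soliton equation reads
\begin{equation}\label{eq_ODE}
P'=\tfrac12-3k=\phi P+G,\qquad F_B=P'+3\phi P+P^2,
\end{equation}
and it implies
\begin{equation}\label{eq_ODE2}
\Theta'=-\phi G,\qquad k'=\phi G-kP,\qquad G'=2kP-4\phi G,\qquad k(0)=\Theta(0)=\tfrac{2-F_*}{12}.
\end{equation}
Let $\td a$ solve $\td a''=k\td a$ with $\td a(0)=1$ and $\td a'(0)=\mu$. Put
\[ \psi=\td a'/\td a,\qquad\lambda=\phi-\psi=\frac1{a\td a},\qquad\Xi=2P\psi+3\psi^2-\tfrac12,\qquad I_\infty=\int_0^\infty\td a^{-2}dt. \]
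Note that $a/\td a=\int_0^t\td a^{-2}$. Define $t_1$ by $F_B(t_1)=1$, and set
\[ \Lambda=\lim_{t\to\infty}a',\qquad \rho=\frac{\Lambda}{I_\infty\td a}. \]
We call $\rho$ the \emph{depth}.

\begin{Lemma}\label{Lem_model}
The following holds, with constants independent of $F_*$.
\begin{enumerate}[label=(\alph*)]
\item For $t>0$ the functions $k,G,P,\psi,\Xi$ are positive, and $k,\Theta,\psi$ are decreasing. Moreover $\Theta<\frac16$, $P\leq\sigma F_B$, and $\mu-\psi,\,|\psi'|,\,P'\leq C\min\{F_B,1\}$.
\item On $[0,t_1]$ we have $F_B\asymp F_*e^{\sigma t}$ and $\td a\asymp e^{\mu t}$. Also $\Lambda\asymp e^{\mu t_1}$, so $F_B\asymp\rho^{-\beta}$ on $[0,t_1]$.
\item On $[t_1,\infty)$ we have $P\asymp\sqrt{F_B}\asymp1+t-t_1\asymp\rho^{-1}$ and $\phi\asymp\psi\asymp\rho$. The model is asymptotic to the cone over $\Lambda^2g_{S^3}$.
\item For $t\geq1$ we have $\Xi\geq c\min\{F_B,1\}$ and $\lambda\asymp\rho^2\Lambda^{-2}$.
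\end{enumerate}
\end{Lemma}

\begin{proof}
We have $P>0$ because $\triangle_fF_B=F_B$. By \eqref{eq_ODE2}, $k$ and $G$ stay positive. So $\Theta$ decreases, and the solution exists for all $t$. Near $t=0$ we have $G\sim kPt/3$, hence $k'<0$. At a zero of $k'$ we would have $k''=(\phi'-2\phi^2)G-kP'<0$, so $k'<0$ throughout. Since $\psi'=k-\psi^2$ is initially negative, $\psi$ decreases as well. Thus $\frac16-\frac13P'=k\leq\psi^2\leq\frac16$. One computes
\[ (\td a^2\Xi)'=2P\td a^2(k+\psi^2),\qquad\Xi(0)=0. \]
So $\Xi>0$, and therefore $3\phi+P>3\psi+P>3\mu$. The function $\pi=P/F_B$ satisfies $\pi'=1-(3\phi+P)\pi-\pi^2$, so $\pi\leq\sigma$ by \eqref{eq_const}. This proves (a).

On $[0,t_1]$, \eqref{eq_ODE} gives $F_B/8\leq P'\leq F_B$. Hence $\int_0^tF_B\leq8F_B$, and so $\td a\asymp e^{\mu t}$. On $[1,t_1]$ we have $(\sigma-\pi)'\leq-(\sigma-\pi)+C(\lambda+F_B)$. So the integral of $\sigma-\pi$ is bounded, and $F_B\asymp F_*e^{\sigma t}$.

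On $[t_1,\infty)$ we have $\frac18\leq P'<\frac12$. The function $\phi P=\frac12-k-2\Theta$ is increasing, and it is at least $c$ at $t_1$, because $\phi^2\geq k\geq k(0)e^{-F_B}$. So $\phi\asymp P^{-1}$ and $G\leq2\phi^2\leq CP^{-2}$. Thus $(\log(P/a))'=G/P$ is integrable, which gives $a\asymp a(t_1)P$ and $\Lambda\asymp a(t_1)$. Also $k=O(t^{-4})$ by \eqref{eq_ODE2}. This proves (b) and (c), and (d) follows from the formulas for $\Xi$ and $\lambda$.
\end{proof}

In particular $\Lambda\to\infty$ as $F_*\to0$.

\subsection{A comparison theorem}
\begin{Proposition}\label{Prop_comparison}
Let $(M^4,g,F)$ be a gradient expanding soliton asymptotic to $dr^2+r^2h$, where $R_h>6\Lambda^{-2}$. Then $F\geq F_*$, and the function $t:=F_B^{-1}(F)$ is $1$-Lipschitz.
\end{Proposition}

\begin{proof}
Define $\Phi$ on $[F_*,\infty)$ by $\Phi(F_B)=P^2$. Then
\[ \Phi'=2P',\qquad\Phi''=6k-6\phi G/P,\qquad\Phi'(F_*)=\tfrac12F_*,\qquad\Phi''(F_*)=\tfrac13(2-F_*). \]
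Extend $\Phi$ to $(0,F_*]$ by its quadratic Taylor polynomial. If $F_*\leq\frac12$, then on $(0,F_*)$ we have $\Phi<0$, $\Phi'\leq F/2$ and $\Phi''\leq1-F$.

It suffices to show that $D=|\nabla F|^2-\Phi(F)\leq0$. For large $F$, $D$ is the scalar curvature of the model at the same value of the potential, minus $R$. So $FD\to\frac14(6\Lambda^{-2}-R_h)<0$ at infinity. If the claim fails, then $e^{F/2}D$ has a positive maximum. At that point $\nabla D=-\frac12D\nabla F$, and the Bochner formula gives, with $Y=|\nabla F|^2$,
\begin{equation}\label{eq_max}
0\geq2|\nabla^2F|^2+Y-\Phi'F-\Phi''Y+D\big(\tfrac12F-\tfrac14Y\big).
\end{equation}

Suppose first that $F\leq F_*$. Since $|\nabla^2F|^2\geq\frac14(F-Y)^2$ and $Y<F$, the right-hand side is at least
\[ Y(1-F-\Phi'')+F(\tfrac12F-\Phi')+\tfrac14DF>0. \]

Suppose next that $F>F_*$. Then $\nabla F\neq0$ is an eigenvector of $\nabla^2F$ with eigenvalue $P'-D/4$, and $\triangle F=P'+3\phi P-D$. Hence
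\[ |\nabla^2F|^2\geq(P'-D/4)^2+3(\phi P-D/4)^2. \]
In \eqref{eq_max} the terms without $D$ cancel, by the Bochner formula on the model. Using \eqref{eq_ODE}, we are left with
\[ 0\geq D\big(1-\Phi''-\tfrac12F+\tfrac34\Phi\big)+\tfrac14D^2=D\big(\tfrac32G+6\phi G/P+\tfrac14P^2\big)+\tfrac14D^2>0. \]
Both cases are impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_proper}}
\begin{proof}
Consider solitons whose cones converge in $\CONE_+(\partial X)$. By Proposition~\ref{Prop_comparison} we have $F\geq F_*$ for a uniform $F_*>0$. By \ref{B_gauge} the geometry is controlled on $\{r\geq R_0\}$. Since $F$ is subharmonic, $F$ and $|\nabla F|$ are uniformly bounded on the complement of this set.

By Lemma~\ref{Lem_basic}(b), every point is within bounded distance of $\{r\geq R_0\}$. This gives the diameter bounds in \ref{B_compact}. Volume comparison for $\hat g$ gives the volume bound, and Lemma~\ref{Lem_basic}(a) gives the curvature bound. So $\Pi$ is proper over $\CONE_+(\partial X)$.

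Shrinking the link connects any cone in $\CONE_+(\partial X)$ to one with $R\geq0$ along a line segment in $\CONE_+(\partial X)$. The remaining statements follow from \ref{B_scal} and \ref{B_degree}.
\end{proof}

\section{Stability of solitons over wide cones}\label{sec_stable}
\subsection{Statement of the main result}\label{subsec_setup}
Fix $X$ as in \eqref{eq_X}. The interior of each summand is a quotient of $\IH^4$ by a finite or cyclic group. Removing small half-spaces and gluing along their boundaries (Klein combination), we obtain
\[ X=(\IH^4\cup\Omega)/\Gamma, \]
where $\Gamma$ is convex cocompact and $\Omega\subset S^3$ is its domain of discontinuity. In particular $X$ is admissible.

As the half-spaces shrink, the Poincar\'e series of $\Gamma$ at any fixed positive exponent is dominated by a geometric series whose ratio tends to zero. So we may assume that the critical exponent, normalized for curvature $-1$, is less than $\frac12$. Then the conformal class on $\partial X=\Omega/\Gamma$ has positive Yamabe constant \cite{Na}, and it contains a metric $h$ with $R_h=6$ \cite{Sc}. For the model with parameters $F_*,\Lambda$ put
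\[ h_\Lambda=(\Lambda^2-1)h,\qquad\gamma_\Lambda=dr^2+r^2h_\Lambda. \]

\begin{Proposition}\label{Prop_stable}
If $F_*$ is sufficiently small, then $-L_g$ has index and nullity zero for every soliton in $\MMgrad(X)$ asymptotic to $\gamma_\Lambda$.
\end{Proposition}

For the rest of the section we fix such a soliton $M$, with universal cover $\td M\approx\IR^4$. Constants do not depend on $\Lambda$ or on the soliton. Proposition~\ref{Prop_comparison} applies, so we may regard $P,\phi,\psi,\rho,\ldots$ as functions on $M$ by composing them with $t$. We write
\[ F_1=\min\{F,1\},\qquad\bar r=\max\{1,\sqrt F\}. \]

\subsection{The defect}
Where $t>0$, define
\[ Q=1-|\nabla t|^2\in[0,1],\qquad E=\nabla^2t-\phi\,(g-dt^2). \]
If $R_B(F)$ denotes the scalar curvature of the model as a function of its potential, then
\begin{equation}\label{eq_QE}
P^2Q=R-R_B(F),\qquad PE=\Ric+(\tfrac12-\phi P)g-G\,dt^2.
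\end{equation}

\begin{Lemma}\label{Lem_defect}
There is a constant $C$ such that, with $T_0=t_1+C$, the following holds.
\begin{enumerate}[label=(\alph*)]
\item On $\{t\geq T_0\}$ we have $\rho^{-4}Q+\rho^{-5}|\nabla Q|+\rho^{-6}|E|^2\leq C_K(\Lambda^{-4}+\rho^K)$ for every $K$.
\item Suppose that $t(x)\geq2$ and that the geometry of $B(x,1)\subset\td M$ is bounded. Then $Q$ satisfies the weak Harnack inequality near $x$, and at $x$
\[ |\nabla Q|+|E|^2\leq C\bar r^{\,j}Q^{0.99}. \]
Here $C$ depends on the geometric bounds, and the exponent $j$ is universal.
\item On $\{t\geq T_0\}$ we have $\nabla^2F\geq\frac14g$. For any geodesic segment in this set, the radial projection to $(\partial X,h_\Lambda)$ has length at most $C$. If $t$ increases along the segment, then $\int\psi\,(1-\dot t)\,ds\leq C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The constants in \ref{B_gauge} are uniform for the smooth cones $\gamma_\Lambda$ and for the cones of the models. Expand the Ricci flow in \ref{B_gauge} into its Taylor polynomial at time $0$. This expresses $g$ and its derivatives up to a relative error $O(r^{-K})$. The coefficients are powers of $r$ times natural tensors on the link, which are universal polynomials in the curvature of the link and its covariant derivatives.

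A term involving $i$ derivatives of $h_\Lambda$ has size $O(\Lambda^{-i})$. So the coefficients differ from those of the model by $O(\Lambda^{-2})$. For the scalars $R$ and $|\nabla F|^2=\frac14r^2g_{rr}$ they differ only by $O(\Lambda^{-4})$. Indeed, the only scalar invariants with $i<4$ are $1$ and the scalar curvature of the link, and $R_{h_\Lambda}=6\Lambda^{-2}+O(\Lambda^{-4})$. Now use \eqref{eq_QE} and $P\asymp r\asymp\rho^{-1}$.

(b) From $\triangle_fF=F$ we get
\[ \triangle_ft=3\phi+P+QP'/P,\qquad \tr E=Q(P+P'/P-\phi). \]
Also $E(\nabla t)=-\frac12\nabla Q-\phi Q\nabla t$ and $(3\phi+P)'=\frac12-3\phi^2$. The Bochner formula for $|\nabla t|^2$ then gives
\[ \tfrac12\triangle_fQ+(\phi+P'/P)\langle\nabla t,\nabla Q\rangle+qQ=-|E|^2, \]
where $|q|\leq C\bar r$ for $t\geq1$. Work on balls of radius $c/\bar r$. The weak Harnack inequality bounds $\int Q$ in terms of $Q(x)$, and testing with a cutoff function bounds $\int|E|^2$ in terms of $\int Q$. All derivatives of $Q$ and $E$ are bounded on these balls, so interpolation proves the claim.

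(c) We have $\nabla^2F=\frac12g+O(1/F)$ and $|\nabla F|^2=F+O(1)$. Consider a segment on which $F$ increases from the value $F_0$. Then $F\geq F_0+s^2/8$ and $(F-\dot F^2)^{\boldsymbol\cdot}=O(\dot F/F)$. So the angle $\theta$ with $\nabla F$ satisfies $\sin^2\theta+(1-\dot t)\leq C(F_0+\log F)/F$. The integrals of $F^{-1/2}\sin\theta$ and $F^{-1/2}(1-\dot t)$ are therefore bounded. A general segment consists of at most two monotone pieces.
\end{proof}

\subsection{A differential inequality for distance functions}
Let $\Sigma=\{t=T\}\subset\td M$, with the metric $\bar h=\rho(T)^2g|_\Sigma$. As $T\to\infty$, this converges smoothly to the lift of $h_\Lambda$ to $\Omega$. We choose $T=T(\Lambda)$ so large that every error below that tends to zero as $T\to\infty$ is less than $\Lambda^{-10}$. Derivatives and integrals on $\Sigma$ refer to $\bar h$.

For $z\in\Sigma$, let $\Sl(z)$ be the infimum of $Q$ over the points of $\{T_0\leq t\leq T_0+1\}$ whose radial projection is within distance $2C$ of $z$, where $C$ is the constant in Lemma~\ref{Lem_defect}(c). Put
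\[ Y=\tfrac34|S^3|^{2/3},\qquad\nu(x)=|B(x,1)|\big/|B_{\IH^4}(1)|. \]

Geodesics from $x$ that minimize up to $\Sigma$ meet it transversally. So if $d(x,\cdot)|_\Sigma$ has a smooth lower support function at $z$, then $z$ is neither conjugate to $x$ nor joined to it by two minimizing geodesics. That is, $z\notin\Cut(x)$. By semiconcavity, $\Sigma\cap\Cut(x)$ is therefore a closed null set.

\begin{Proposition}\label{Prop_key}
Let $0\leq\tau\leq1$ and suppose that the geometry of $\{F\geq\tau/2\}\subset\td M$ is bounded. Below, $C$ may depend on these bounds, while $C_0$ and $c$ do not. For $x\in\td M$ put $b=\frac\mu2d(x,\cdot)|_\Sigma$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $L:=\rho(x)\geq C$. Then $\nu(x)\leq1+C_0F(x)$, and there is a continuous function $\WW$ on $\Sigma\setminus\Cut(x)$ with
\[ 0\leq\WW\leq C_0L^{-2},\qquad\|\WW\|_{L^{3/2}}\leq(1+C_0F(x))\,\nu(x)^{2/3}\,Y, \]
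such that at every $z\in\Sigma\setminus\Cut(x)$ with $|\nabla b|\leq1/C$
\begin{equation}\label{eq_key}
\triangle b\leq(1+\chi)(|\nabla b|^2+\WW)-(1-\chi)\tfrac34\Lambda^{-2}-c\,\Sl.
\end{equation}
Here $\chi=C_0\tau+C(L^{-6/5}+|\nabla b|^{6/5})$.
\item Suppose that $x\in\Sigma$ and $\Lambda\geq C$. Then \eqref{eq_key} holds with $L=\Lambda$ and $\WW=\Sl=0$ at all such $z$ with $d_{\bar h}(x,z)\geq C_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first prove (a). Let $\alpha:[0,\ell]\to\td M$ be the minimizing unit speed geodesic from $x$ to $z$. A dot denotes its arclength derivative, and a prime denotes $d/dt$. Let $\theta$ be the angle between $\dot\alpha(\ell)$ and the normal of $\Sigma$, and write $\rho_T=\rho(T)$.

\smallskip\noindent
\emph{Step 1: The Riccati inequality.} Along $\alpha$ put $\eps=1-\dot t\in[0,2]$, $H=\triangle d(x,\cdot)$ and
\[ A(s)=\exp\int_0^s\psi,\qquad I(s)=\int_0^sA^{-2},\qquad y=AI,\qquad U=H-3\dot y/y. \]
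Then $\dot y/y=\psi+I/y^2$ and $\ddot y=(k-\eps\psi')y$. We have $\Ric(\dot\alpha,\dot\alpha)=\ddot F-\frac12$ and $\dot F=P-P\eps$. So the inequality $\dot H\leq-\frac13H^2-\Ric(\dot\alpha,\dot\alpha)$ gives
\[ (y^2U)^{\boldsymbol\cdot}\leq y^2\big((P'+3\psi')\eps+(P\eps)^{\boldsymbol\cdot}\big). \]
Since $P'+3\psi'=\frac12-3\psi^2$, this says that
\begin{equation}\label{eq_Riccati}
\big(y^2(U-P\eps)\big)^{\boldsymbol\cdot}\leq-\eps\,(\Xi y^2+2PI).
\end{equation}
In particular $U\leq P\eps$.

As $\psi$ decreases and $\dot t\leq1$, we have $A(s+s')/A(s)\geq\td a(t(s)+s')/\td a(t(s))$. By Lemma~\ref{Lem_model} and $\sigma<2\mu$, it follows that
\begin{equation}\label{eq_I}
I(\ell)\leq\frac{1+C_0F(x)}{2\mu},\qquad A\geq\frac L\rho,\qquad I(\ell)-I\leq C_0\bar rA^{-2}.
\end{equation}
We claim that for all $s\leq\ell$
\begin{equation}\label{eq_absorb}
\int_0^s\eps\,\big(2P(I(\ell)-I)-\tfrac12\Xi y^2\big)\leq C_0F(x).
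\end{equation}
Indeed, $P\leq C_0F_1\bar r$ and $\bar r\leq C_0A$, so $P(I(\ell)-I)\leq C_0F_1$. On the other hand, $\Xi y^2\geq cF_1A^2$ if $s\geq1$ and $t\geq1$. So the integrand is negative if $s\geq C_0$ and $t\geq1$. Everywhere else it is at most $C_0F(x)A^{-2}$.

\smallskip\noindent
\emph{Step 2: The potential.} Define
\[ \kappa=\max\Big\{0,\int_1^\ell U\,ds-\log\cos\theta\Big\},\qquad\WW(z)=\tfrac34\,(y(\ell)\rho_T)^{-2}e^{-2\kappa/3}. \]
By \eqref{eq_I} we have $\WW\leq C_0L^{-2}$. The Jacobian of the exponential map in polar coordinates is $J=y^3\exp\int_0^sU$. Parameterizing $\Sigma\setminus\Cut(x)$ by initial directions, we get
\[ \int_\Sigma\WW^{3/2}=(\tfrac34)^{3/2}\int\frac{J(\ell)}{y(\ell)^3e^\kappa\cos\theta}\leq(\tfrac34)^{3/2}\int\frac{J(1)}{y(1)^3}. \]
For $s\leq1$ we have $U\leq C_0F(x)$ and $y=(1+O(F(x)))\mu^{-1}\sinh\mu s$. So $J/y^3$ is non-increasing there up to a factor $1+C_0F(x)$. This gives the bounds on $\nu(x)$ and $\|\WW\|_{L^{3/2}}$.

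\smallskip\noindent
\emph{Step 3: The angle on a final segment.} Put
\[ p=\frac{\sin\theta}{\rho_T}=\frac2\mu|\nabla b|,\qquad\omega=p+\Lambda^{-1},\qquad\delta=\omega\rho. \]
We may assume that $\omega$ is small. Let $s_1\geq1$ be minimal such that on $[s_1,\ell]$
\begin{equation}\label{eq_stop}
F\geq\tau,\qquad\rho\leq\omega^{-9/10},\qquad Q\leq\delta^{3/2}.
\end{equation}
There $\delta\leq\omega^{1/10}$ and $\lambda\leq C_0\delta^2$. Fix a small universal $\eta>0$, and let $s_2$ be the time at which $\bar r=\omega^{-\eta}$. Lemma~\ref{Lem_defect}(a) with large $K$ shows that $s_1+1<s_2$ and
\begin{equation}\label{eq_far}
Q\leq C\delta^4,\qquad|\nabla Q|\leq C\rho\delta^4,\qquad|E|\leq C\rho\delta^2\qquad\text{on }[s_2,\ell].
\end{equation}
By Lemma~\ref{Lem_defect}(b) and the choice of $\eta$,
\begin{equation}\label{eq_mid}
\bar r\leq\delta^{-0.01},\qquad|\nabla Q|+|E|^2\leq\delta^{-0.01}Q^{0.99}\qquad\text{on }[s_1,s_2].
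\end{equation}

Let $\xi=\dot\alpha-\nabla t$ and $m=\frac12|\xi|^2$. Then $\eps=m+\frac12Q$ and $\langle\xi,\nabla t\rangle=\frac12Q-m$. From
\[ \nabla_{\dot\alpha}\xi=\tfrac12\nabla Q-\phi\big(\xi-\langle\xi,\nabla t\rangle\nabla t\big)-E(\xi) \]
we obtain an approximate Clairaut relation:
\begin{equation}\label{eq_Clairaut}
|\dot m+2\phi m|\leq|\xi|\,\RR,\qquad\RR:=|\nabla Q|+|E||\xi|+\phi Q+\phi|\xi|^3.
\end{equation}
It implies
\[ \big|(|\xi|/\rho)^{\boldsymbol\cdot}\big|\leq\rho^{-1}(\RR+\lambda|\xi|+\psi\eps|\xi|). \]
As long as $|\xi|\leq2\delta$ we have $\dot t\geq\frac12$. The right-hand side is then at most $C\omega\delta^{0.47}$ on $[s_1,s_2]$ and at most $C\omega\delta^2$ on $[s_2,\ell]$. Its integral is much smaller than $\omega$. Since $|\xi|/\rho\leq\omega$ at $\ell$, we conclude that on $[s_1,\ell]$
\begin{equation}\label{eq_xi}
|\xi|\leq2\delta,\qquad\dot t\geq\tfrac12,\qquad y\rho\asymp y(\ell)\rho_T.
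\end{equation}
The last statement holds with universal constants, because $(\log(A\rho))^{\boldsymbol\cdot}=\psi\eps$ has small integral and $I\asymp1$.

\smallskip\noindent
\emph{Step 4: An almost monotone quantity.} Put $P_1=P+\psi-\mu\leq P$ and
\[ Z=U-P\eps+P_1m=U-\tfrac12PQ-(\mu-\psi)m. \]
We have $|P_1|\leq C_0F_1\bar r$ and $|P_1'|\leq C_0F_1$. By \eqref{eq_Riccati} and \eqref{eq_Clairaut},
\[ (y^2Z)^{\boldsymbol\cdot}\leq y^2\Big({-\tfrac12}\Xi Q+m\,(P_1'-\Xi-2\lambda P_1)-P_1'm\eps+|P_1||\xi|\RR\Big). \]
The coefficient of $m$ almost cancels. Indeed, \eqref{eq_ODE} and $\phi'=-\frac12G-a^{-2}$ give
\[ P_1'-\Xi-2\lambda P_1=4\lambda(\phi+\psi-\td a/a)+2\lambda(\mu-\psi)\leq C_0\lambda F_1. \]
For the inequality, note that
\[ \frac a{\td a}(\phi+\psi)-1=\int_0^t2\big(\psi(t)-\psi(t')\big)\td a^{-2}\,dt'\leq0. \]

On $[s_1,s_2]$, \eqref{eq_mid} and Young's inequality give $\bar r\delta\RR\leq c_0Q+C\delta^{3.9}$ for any fixed $c_0>0$. On $[s_2,\ell]$, \eqref{eq_far} gives $\RR\leq C\rho\delta^3$. Since $\Xi\geq cF_1$, we obtain
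\[ (y^2Z)^{\boldsymbol\cdot}\leq y^2\big({-\tfrac14}\Xi Q+CF_1\delta^{3.9}\big)\qquad\text{on }[s_1,\ell]. \]
Write $\mathcal N=(y(\ell)\rho_T)^2$. By \eqref{eq_xi} and Lemma~\ref{Lem_model}, the error term contributes at most
\[ C\mathcal N\omega^{3.9}\int\rho^{1.9}F_1\,dt\leq C\mathcal N\omega^{3.9-0.9(1.9-\beta)}\leq C\mathcal N\omega^{3.2}. \]

At $s_1$ we have $y^2P_1m\leq C_0\mathcal N\omega^2F_1\bar r$. There are four cases.
\begin{itemize}
\item If $s_1=1$, this is at most $C_0\mathcal N\omega^2F(x)$.
\item If $F=\tau$ at $s_1$, it is at most $C_0\mathcal N\omega^2\tau$.
\item If $\rho=\omega^{-9/10}$ at $s_1$, it is at most $C_0\mathcal N\omega^{3.2}$, since $0.9\beta>1.2$.
\item If $Q=\delta^{3/2}$ at $s_1$, then by \eqref{eq_mid} we have $Q\geq\frac12\delta^{3/2}$ on a following interval of length $c\delta^{0.025}$. So $\int_{s_1}^\ell\Xi Qy^2\geq c\mathcal N\rho^{-2}F_1\delta^{1.525}$. This is much larger than $\mathcal N\omega^2F_1\bar r=\mathcal N\rho^{-2}F_1\bar r\delta^2$.
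\end{itemize}
Recall that $F(x)\asymp L^{-\beta}$ and $L\leq C_0\Lambda$. Integrating \eqref{eq_Riccati} over $[0,s_1]$, we get in all cases
\begin{equation}\label{eq_Z}
y^2Z\big|_\ell\leq-\int_0^{s_1}\eps(\Xi y^2+2PI)-\tfrac18\int_{s_1}^\ell\Xi Qy^2+\chi\omega^2\mathcal N,
\end{equation}
after adjusting the constants in $\chi$.

The same computation gives $y^2Z\leq C\omega^{2-\eta}\mathcal N$ on $[s_2,\ell]$. So $U\leq C\omega^{2-\eta}\rho^2$ there. On $[s_1,s_2]$ we have $U\leq P\eps\leq CF_1\bar r\delta^{3/2}$, whose integral is at most $C\omega^{1.5-0.9(1.5-\beta)}$. Hence
\begin{equation}\label{eq_kappa}
\kappa\leq\kappa_1+C\omega^{6/5},\qquad\kappa_1:=\int_0^{s_1}P\eps.
\end{equation}

\smallskip\noindent
\emph{Step 5: Conclusion.} By \eqref{eq_absorb}, \eqref{eq_Z} and $\eps\geq\frac12Q$,
\[ (y^2Z+3I)\big|_\ell\leq3I(\ell)(1-\tfrac23\kappa_1)+C_0F(x)-\tfrac18\int_0^\ell\Xi Qy^2+\chi\omega^2\mathcal N. \]
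By \eqref{eq_I}, the sum of the first two terms is at most $\frac3{2\mu}(1+C_0F(x))e^{-2\kappa_1/3}$; for $\kappa_1\geq3$ it is negative. By Lemma~\ref{Lem_defect}(c) we have $y^2\geq c\mathcal N$ where $\alpha$ crosses $\{T_0\leq t\leq T_0+1\}$. So the integral is at least $c\mathcal N\Sl(z)$. Using \eqref{eq_kappa}, we find
\begin{equation}\label{eq_end}
\tfrac\mu2\rho_T^{-2}\,(Z+3I/y^2)\big|_\ell\leq(1+\chi)\WW-c\,\Sl+\chi\omega^2.
\end{equation}

It remains to pass to the intrinsic Laplacian. Let $d=d(x,\cdot)$ and let $n$ be the outward normal of $\Sigma$. Hessian comparison on the conical end gives $\nabla^2d\leq C\rho_Tg$ at $z$. Hence $\nabla^2d(n,n)\geq\sin^2\theta\,(H-C\rho_T)$. The mean curvature of $\Sigma$ is $3\phi+O(\rho_T^3)$. Therefore
\[ \triangle_{g|_\Sigma}d\leq\cos^2\theta\,(H-3\phi)+C\rho_T^3. \]
Moreover,
\[ H-3\phi=Z+3I/y^2+\tfrac12PQ+(\mu-\psi)m-3\lambda. \]
As $T\to\infty$, up to errors that tend to zero,
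\[ \cos\theta=1,\qquad\rho_T^{-2}PQ=0,\qquad\rho_T^{-2}(\mu-\psi)m=\tfrac\mu2p^2,\qquad\rho_T^{-2}\lambda=I_\infty\Lambda^{-2}. \]
Since $I_\infty\geq\frac1{2\mu}$ and $\frac\mu2p=|\nabla b|$, \eqref{eq_end} now gives \eqref{eq_key}.

\smallskip
For (b), Lemma~\ref{Lem_defect}(c) shows that $\alpha$ must enter $\{t<T_0\}$. So at $s=1$ we have $\dot t<0$, and $H\leq C_0\leq P\eps$. Take $y=A$, so that $\dot y/y=\psi$. Then $U-P\eps\leq0$ at $s=1$, and \eqref{eq_Riccati} holds without the term containing $I$. Repeat Steps 3--5, starting at $s=1$. The case $s_1=1$ does not occur, and $\kappa$ is not needed.
\end{proof}

\subsection{The deep region}
We combine \eqref{eq_key} with the sharp Sobolev inequality through the following test functions.

\begin{Lemma}\label{Lem_test}
Let $\Lambda^{-6/5}\leq\chi_0\leq\frac1{20}$ and $1\leq L\leq C_0\Lambda$. Let $\WW'$ be continuous on the complement of a closed null set in $\Sigma$, with $0\leq\WW'\leq C_0L^{-2}$ and $\|\WW'\|_{L^{3/2}}\leq(1-10\chi_0)Y$. Then there is a smooth function $b_0\leq0$ on $\Sigma$ with $|\nabla b_0|\leq C_0'/L$ such that, off the null set,
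\[ \triangle b_0\geq(1+\chi_0)(|\nabla b_0|^2+\WW')-(1-2\chi_0)\tfrac34\Lambda^{-2}. \]
\end{Lemma}

\begin{proof}
Put $q=(1-2\chi_0)\frac34\Lambda^{-2}$. The lift of $h_\Lambda$ is conformal to a domain in $S^3$, and it has scalar curvature $6/(\Lambda^2-1)$. So for compactly supported $u$
\[ \int|\nabla u|^2+qu^2\geq(1-3\chi_0)Y\|u\|_{L^6}^2. \]
Choose a smooth $\overline\WW\geq(1+\chi_0)^2\WW'$ with $\overline\WW\leq2C_0L^{-2}$ and $\|\overline\WW\|_{L^{3/2}}\leq(1-4\chi_0)Y$. Then $-\triangle+q-\overline\WW$ is coercive on $H^1$. So there is a function $w\geq1$ with $w-1\in H^1$ and
\[ -\triangle w+(q-\overline\WW)w=q. \]
Since $|\triangle w|\leq CL^{-2}w$ and $\bar h$ has bounded geometry at scale $L$, the Harnack inequality and local estimates give $|\nabla w|\leq C_0'w/L$. Take $b_0=-(1+\chi_0)^{-1}\log w$.
\end{proof}

\begin{Lemma}\label{Lem_deep}
The geometry of $\td M$ is bounded, uniformly in $\Lambda$. As $F(x)\to0$, the curvature tensor at $x$ converges to that of $\IH^4$, again uniformly in $\Lambda$.
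\end{Lemma}

\begin{proof}
Fix a small $\tau>0$. By \ref{B_gauge}, Lemma~\ref{Lem_basic} and volume comparison for $\hat g$, the geometry of $\{F\geq\tau/2\}$ is uniformly bounded. Let $x$ have large depth $L$, and put $\chi_0=C_0\tau+C(\tau)L^{-6/5}$ with $C(\tau)$ large.

Suppose that the function $\WW$ from Proposition~\ref{Prop_key} satisfies $\|\WW\|_{L^{3/2}}\leq(1-10\chi_0)Y$, and let $b_0$ be given by Lemma~\ref{Lem_test}. Since $b$ is proper and $b_0\leq0$, the function $b-b_0$ attains a minimum. This point is not in $\Cut(x)$. There $\nabla b=\nabla b_0$, $\chi\leq\chi_0$ and $\triangle b\geq\triangle b_0$, contradicting \eqref{eq_key}.

It follows that $\nu(x)\geq1-C_0\tau-C(\tau)L^{-6/5}$. As $\tau$ was arbitrary, $\nu(x)\to1$ as $F(x)\to0$. Lemma~\ref{Lem_basic}(a) now gives uniform bounds everywhere. Any limit of the balls $B(x,1)$ with $F(x)\to0$ has $\Ric=-\frac12g$ and the volume of a hyperbolic ball. So it is hyperbolic.
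\end{proof}

From now on we use Proposition~\ref{Prop_key} with $\tau=0$.

\subsection{A point of maximal depth}
The next lemma first excludes shortcuts between distant points of $\Sigma$, in the spirit of Witten and Yau \cite{WY}. It then uses a filling radius argument as in \cite{Gr}.

\begin{Lemma}\label{Lem_depth}
There is a point $x$ with $\rho(x)\asymp\Lambda$.
\end{Lemma}

\begin{proof}
We claim that there is a constant $C_1$ such that for $x,z\in\Sigma$ with $\varrho:=d_{\bar h}(x,z)\geq C_1$
\begin{equation}\label{eq_short}
d(x,z)\geq2(T-t_1)+\tfrac2\mu\log\min\{\varrho,\Lambda\}-C.
\end{equation}
By Lemma~\ref{Lem_defect}(c), we have $d(x,z)\geq2(T-T_0)$ for $\varrho\geq C_1$. Let $\zeta$ be a cutoff function that equals $1$ on $[0,c]$ and vanishes on $[2c,\infty)$, for a small $c$. Put
\[ v=\zeta(\varrho/\Lambda)\big(\varrho^{-1}-\varrho^{-3/2}-\Lambda^{-3/2}\varrho^{1/2}\big)+K/\Lambda. \]
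For $C_1\leq\varrho\leq c\Lambda$ we have $\triangle\varrho=2/\varrho+O(\varrho\Lambda^{-2})$, and hence $-\triangle v\geq\frac34\varrho^{-7/2}$. For $\varrho\geq c\Lambda$ we have $|\triangle v|\leq C\Lambda^{-3}$.

Suppose that $b+\log v$ had an interior minimum on $\{\varrho\geq C_1\}$. There Proposition~\ref{Prop_key}(b) would give
\[ -\triangle v+\tfrac12\Lambda^{-2}v\leq\chi|\nabla v|^2/v\leq C\min\{\varrho,\Lambda\}^{-4.2}. \]
This is false if $C_1$ and $K$ are large. So the minimum is attained at $\varrho=C_1$, which proves \eqref{eq_short}.

The bound \eqref{eq_short} descends to the compact orbifold $M_T=\{t\leq T\}\subset M$. Suppose that every point of $M_T$ has distance at most $T-D$ from $\partial M_T$. Recall that $\mu t_1=\log\Lambda+O(1)$. If two points of $M_T$ have distance at most $1$, then by \eqref{eq_short} any nearest boundary points have $\bar h$-distance at most $C_1+Ce^{-\mu D}\Lambda$. For large $D$ and $\Lambda$ this is far below the convexity radius of $\bar h$. A partition of unity and centers of mass then give a continuous map $M_T\to\partial M_T$ whose restriction to $\partial M_T$ is homotopic to the identity. This is impossible, since $[\partial M_T]=0$ in $H_3(M_T;\mathbb Q)$.

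So some point $x\in M_T$ has $d(x,\partial M_T)\geq T-C$. By Lemma~\ref{Lem_defect}(a), points with $T_0\leq t\leq T$ are within distance $T-T_0+C$ of $\partial M_T$. Hence $d(x,\{t\geq T_0\})\geq t_1-C$. Lemma~\ref{Lem_basic}(b) gives $F(x)\leq Ce^{-\sigma t_1}\leq CF_*$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_stable}}
\begin{Lemma}\label{Lem_layer}
For each $\tau>0$ we have $\sup_{\{F\geq\tau\}}Q\to0$ as $\Lambda\to\infty$.
\end{Lemma}

\begin{proof}
Suppose not. By Lemma~\ref{Lem_defect}(a), $Q$ is then bounded below at points where $F$ is bounded. By Lemma~\ref{Lem_basic}(b), these points are within bounded distance of $\{t=T_0\}$. The weak Harnack inequality gives $c_1>0$ such that, for arbitrarily large $\Lambda$, we have $\Sl\geq c_1$ on a unit ball $B(z_0,1)$ in the compact manifold $\Sigma/\Gamma$.

Let $\varrho$ be the distance from $z_0$ in $\Sigma/\Gamma$, so $\varrho\leq C\Lambda$. For $\varrho\geq1$ put $u=\varrho^{-1.1}e^{-K\varrho/\Lambda}$. Extend $u$ over $B(z_0,1)$ with bounded derivatives, and lift it to $\Sigma$. With $q=1.1/\varrho+K/\Lambda$, Laplace comparison gives, for $\varrho\geq1$ and in the sense of lower support functions,
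\begin{equation}\label{eq_u}
|\nabla u|=qu,\qquad\triangle u\geq\big(\tfrac1{121}q^2-Cq/\Lambda\big)u.
\end{equation}

Apply Proposition~\ref{Prop_key}(a) to a lift of the point $x$ from Lemma~\ref{Lem_depth}. Then $\WW\leq C\Lambda^{-2}$ and $\|\WW\|_{L^{3/2}}\leq(1+C\Lambda^{-\beta})Y$. Apply Lemma~\ref{Lem_test} with $\chi_0=\Lambda^{-6/5}$ and $\WW'=(1-20\chi_0)\WW$. For small $\eps_0>0$, consider a minimum point of $b-b_0-\eps_0u$. Comparing \eqref{eq_key} with the inequality for $b_0$, we obtain there
\[ \eps_0\triangle u\leq C\Lambda^{-3.2}+C\eps_0\Lambda^{-1}|\nabla u|+C\eps_0^2|\nabla u|^2-c\,\Sl, \]
where $C$ does not depend on $K$ or $\eps_0$.

Choose $K$ large, then $\eps_0$ small, and then $\Lambda$ large. If $\varrho\leq1$, the inequality contradicts $\Sl\geq c_1$. If $\varrho\geq1$, then by \eqref{eq_u} it gives $\eps_0q^2u\leq C\Lambda^{-3.2}$. But $q^2u\geq c(K)\Lambda^{-3.1}$, which is again a contradiction.
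\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_stable}]
The curvature tensor of the model is $-k\Rm_{S^4}-(\Theta-k)\Rm_{S^3\times\IR}$. So on symmetric 2-tensors $u$ it satisfies $\Rm(u,u)\leq\Theta|u|^2\leq\frac16|u|^2$. We claim that on $M$
\begin{equation}\label{eq_Rm}
\Rm(u,u)\leq\big(\tfrac16+o(1)\big)|u|^2\qquad\text{as }\Lambda\to\infty.
\end{equation}
Where $F$ is small this follows from Lemma~\ref{Lem_deep}, and where $F$ is large it follows from \ref{B_gauge}. At the remaining points, Lemmas~\ref{Lem_layer} and \ref{Lem_defect}(b) show that $Q=E=0$ on any limit of unit balls. Such a limit is locally a warped product, and by \eqref{eq_QE} its Ricci tensor is the limit of those of the models. So its 3-dimensional fiber is Einstein, its Weyl tensor vanishes, and its curvature tensor is the limit of those of the models. This proves \eqref{eq_Rm}.

Since $|\nabla F|\leq P\leq\sigma F$, we have
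\begin{equation}\label{eq_weight}
F\triangle_fF^{-1}=-1+2|\nabla F|^2/F^2\leq-(1-2\sigma^2).
\end{equation}
The existence of this positive supersolution implies
\[ \int|\nabla u|^2e^F\geq(1-2\sigma^2)\int|u|^2e^F. \]
By \eqref{eq_const} and \eqref{eq_Rm}, the quadratic form of $-L_g$ is positive definite for large $\Lambda$.
\end{proof}

\section{Existence over wide cones}\label{sec_existence}
We keep the notation of Subsection~\ref{subsec_setup}. The following construction adapts the method of Graham and Lee \cite{GL}.

\begin{Proposition}\label{Prop_exist}
If $F_*$ is sufficiently small, then $\MMgrad(X)$ contains a soliton asymptotic to $\gamma_\Lambda$.
\end{Proposition}

\begin{proof}
We work equivariantly on a finite regular manifold cover. Near infinity the hyperbolic metric on $\Int X$ has the form
\[ g_H=dt^2+\mu^{-2}\sinh^2(\mu t)\big(h+O(e^{-2\mu t})\big). \]
Since $R_h>0$, Lee's theorem \cite{Lee} provides a positive function $v$ with
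\[ \triangle v=4\mu^2v,\qquad|\nabla v|\leq\mu v,\qquad v=e^{\mu t}\big(1+O(e^{-2\mu t})\big). \]
Both expansions may be differentiated. It follows that
\[ v^\beta\triangle v^{-\beta}\leq-\mu^2\beta(3-\beta)=-(1-2\sigma^2). \]
As $F_*\to0$ we have, locally smoothly, $a\to\mu^{-1}\sinh\mu t$ and $F_B/F_*\to\varphi$, where $\varphi=c_0e^{\sigma t}(1+O(e^{-2\mu t}))$.

Fix a large $t_2$. Define a metric $g_0$, a potential $F_0$ and a weight $w$ by interpolating over $[t_2,t_2+1]$ between
\[ \big(g_H,\;0,\;c_0v^\beta\big)\ \text{ on the core}\qquad\text{and}\qquad\big(dt^2+(1-\Lambda^{-2})a^2h,\;F_B,\;F_B/F_*\big)\ \text{ on the end}. \]
Let $o(1)$ denote a quantity that is arbitrarily small if first $t_2$ is large and then $F_*$ is small. The geometry of $g_0$ is uniformly bounded, and $w\geq c$. The tensors $\nabla^2F_0$, $\nabla\log w$ and $\langle\nabla F_0,\nabla\log w\rangle$ are uniformly bounded, with their derivatives. The inequalities \eqref{eq_Rm} and \eqref{eq_weight} hold for $g_0$, with $w$ as weight and $F_0$ as potential, up to errors $o(1)$.

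The error $\mathcal E=\Ric_{g_0}-\nabla^2F_0+\frac12g_0$ vanishes on the core and is $O(a^{-2})$ on the end. By Lemma~\ref{Lem_model}, for $t\geq t_2$ we have $wa^{-2}\leq Ce^{(\sigma-2\mu)t_2}$. Including the interpolation region, we get $\|w\mathcal E\|_{C^{j,\alpha}}=o(1)$ for any fixed $j$.

For a symmetric 2-tensor $u$ put $g=g_0+u$ and $V=-\nabla F_0-\DIV u+\frac12\nabla\tr u$, where the operators refer to $g_0$. The soliton equation for $(g,V)$ reads
\[ \triangle u+\nabla_{\nabla F_0}u+2\Rm(u)+\mathcal E*u=2\mathcal E+\mathcal Q(u). \]
Here $\mathcal Q$ is at least quadratic in $(u,\nabla u,\nabla^2u)$ and has bounded coefficients. Written in terms of $wu$, the linear operator on the left has the form in \ref{B_Schauder}. Its zeroth order term is at most $\frac13-(1-2\sigma^2)+o(1)<0$. So the contraction mapping principle gives a solution with $\|wu\|_{C^{j+2,\alpha}}=o(1)$.

We obtain an expanding soliton with $g=\gamma_\Lambda+O(r^{-2})$, with derivatives, and $V=-\frac12r\partial_r+O(r^{-2})$. So \ref{B_gauge} applies. Trajectories of $-V$ are asymptotic to radial lines, so the new coordinates at infinity can be normalized to be asymptotic to the old ones. Both pull $g$ back to $\gamma_\Lambda+o(1)$, so they are asymptotically $C^1$-close, and the coordinate change extends to a diffeomorphism of $\Int X$. By Theorem~\ref{Thm_gradient} the soliton is gradient.
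\end{proof}

\section{The main argument}
\begin{proof}[Proof of Theorem~\ref{Thm_degree}]
Choose $F_*$ so small that Propositions~\ref{Prop_stable} and \ref{Prop_exist} apply. The cone $\gamma_\Lambda$ lies in $\CONE_+(\partial X)$. Every soliton over it has index and nullity zero. By Theorem~\ref{Thm_proper} and \ref{B_degree}, $\deg_{\exp}(X)$ is the number of these solitons, and this number is at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
By Perelman's work \cite{Pe}, $N$ is a connected sum of spherical space forms and copies of $S^1\times S^2$. So $N\approx\partial X$ for some $X$ as in \eqref{eq_X}. By Theorems~\ref{Thm_proper} and \ref{Thm_degree}, some soliton in $\MMgrad(X)$ is asymptotic to $dr^2+r^2h$. The last statement follows from \ref{B_scal}.
\end{proof}

\begin{thebibliography}{BCC}
\bibitem[An1]{An90} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
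\bibitem[An2]{An08} M. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008).
\bibitem[BC]{BC} R. Bamler and E. Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.
\bibitem[BCC]{BCC} R. Bamler, E. Chen and R. Conlon, \emph{A non-K\"ahler expanding Ricci soliton with a K\"ahler tangent cone at infinity}, arXiv:2603.25082.
\bibitem[Br]{Br} R. Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, notes (2005). See also B. Chow et al., \emph{The Ricci flow: techniques and applications, Part I}, Chapter 1.
\bibitem[CL]{CL} P.-Y. Chan and Y. Lai, \emph{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.
\bibitem[CLP]{CLP} P.-Y. Chan, M.-C. Lee and L. Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, arXiv:2404.12755.
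\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[CD]{CD} R. Conlon and A. Deruelle, \emph{Expanding K\"ahler-Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).
\bibitem[De]{De} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).
\bibitem[DOS]{DOS} A. Deruelle, T. Ozuch and F. Schulze, \emph{Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.
\bibitem[DJ]{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).
\bibitem[FIN]{FIN} M. Feldman, T. Ilmanen and L. Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. 15 (2005).
\bibitem[GL]{GL} C. R. Graham and J. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
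\bibitem[Gr]{Gr} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).
\bibitem[Lee]{Lee} J. Lee, \emph{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. 3 (1995).
\bibitem[LQS]{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[Na]{Na} S. Nayatani, \emph{Patterson-Sullivan measure and conformally flat metrics}, Math. Z. 225 (1997).
\bibitem[Pe]{Pe} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem[Ra]{Ra} A. Rajan, \emph{Cohomogeneity one expanding Ricci solitons and the expander degree}, arXiv:2510.15192.
\bibitem[Sc]{Sc} R. Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar curvature}, J. Differential Geom. 20 (1984).
\bibitem[SS]{SS} F. Schulze and M. Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013).
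\bibitem[WY]{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999).
\end{thebibliography}

\end{document}
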